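# One-pass submodular matching: the optimal ratio lies between 3.7 and 3.91

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to within 6%, how well a one-pass semi-streaming algorithm can maximize a nonnegative submodular function over the matchings of a simple graph. Ratio 3.907 is achievable, even for non-monotone functions. Ratio 3.7 is impossible, even for coverage functions on bipartite graphs. Neither statement restricts running time; in polynomial time we obtain 4.198 for monotone functions. We also give one-pass algorithms for $p$-matchoids with ratio $p+\varepsilon$ for linear objectives, as conjectured by Garg, Jordan and Svensson for matroid intersection, and $(\sqrt p+1)^2+\varepsilon$ for monotone submodular objectives.

## 1. Introduction

The edges of a simple $n$-vertex graph arrive once, in adversarial order. A nonnegative submodular function $f$ on edge sets can be queried on stored edges. Using $n\,\mathrm{polylog}\,n$ memory, the algorithm must output a matching $M$. It has *ratio* $\alpha$ if $\mathbb E f(M)\ge \mathrm{OPT}/\alpha$.

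**Previous results.** For linear $f$ the optimal ratio is 2. Paz and Schwartzman [PS] achieve $2+\varepsilon$, and Assadi, Jiang and Xiang [AJX] rule out every constant below 2.

For monotone $f$, the upper bound went from 7.75 [CK] to 5.828 (Levin and Wajc [LW]) to 4.525 (Hajiaghayi, Monemizadeh and Yang [HMY]). For non-monotone $f$, the best bound we know of is 7.464 [LW].

The lower bound went from a conditional 1.914 [LW], to 2.692 on multigraphs [FNSZ22], to 3 [HMY]. Whether 3 is achievable is left open in [HMY]. For one matroid constraint and monotone $f$, ratio 3.147 is achievable [FLNSZ] and 3.139 is not [HMM].

**New results.** Let $\nu$ be the maximum size of a matching, and let a word hold an edge or a number. Put
$$r^*=\min_{\beta>0}\,(1+\beta)\coth(\beta/2)=3.9065\ldots,$$
where the minimum is attained at $\beta\approx1.729$.

**Theorem 1.** For every $\varepsilon>0$ there are one-pass algorithms using $O_\varepsilon((\nu+1)\log^2 n)$ words with the following guarantees.

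- (a) Ratio $r^*+\varepsilon$ for every nonnegative submodular $f$. This algorithm is deterministic and takes exponential time.
- (b) Ratio $2+2\ln 3+\varepsilon$ for monotone $f$, in randomized polynomial time. Here $2+2\ln3<4.198$.

**Theorem 2.** There is $c>0$ such that, for infinitely many $n$, no randomized one-pass algorithm with $n^{1+c/\log\log n}$ bits of memory has ratio 3.7. This holds for weighted coverage functions on simple bipartite graphs, with unlimited computation and unlimited queries on edges that have arrived.

A *$p$-matchoid* consists of matroids on subsets $N_i$ of a ground set, with each element in at most $p$ of the $N_i$. A set is feasible if its intersection with each $N_i$ is independent. Examples are $p$-uniform hypergraph matching and the intersection of $p$ matroids.

**Theorem 3.** For a $p$-matchoid on $n$ elements whose feasible sets have size at most $k$, there are deterministic polynomial-time one-pass algorithms storing $O_{p,\varepsilon}(k\log^2n)$ elements, with ratio $p+\varepsilon$ for nonnegative linear $f$ and $(\sqrt p+1)^2+\varepsilon$ for monotone submodular $f$.

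For large $p$, both ratios were previously about $4p$ [B, CK, CGQ]. The new ratios were known for two matroids [GJS], and for hypergraph $b$-matching with one extra matroid [HS]. The ratio $p+\varepsilon$ for $p$ matroids was conjectured in [GJS].

Theorem 2 answers the question of [HMY] negatively, and shows that matching is strictly harder than a single matroid. Together with Theorem 1, it shows that dropping monotonicity costs less than 6%. We do not determine the exact constant, or whether $r^*$ is achievable in polynomial time.

**Ideas and credit.** The algorithm keeps many prices at each vertex, updated as in [HS]. It accepts edges against an exponentially weighted sum of these prices, a device from online ad allocation [FKMMP]. As in [HMY], marginals are measured against a sparse sample of the stored edges, and the stored part of the optimum is treated separately. Sparse sampling also handles non-monotonicity, as in [AEFNS]. Our rounding lemma extends the monotone rounding result of [HMY], by a different proof.

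The lower bound combines the opposite random walks of [AJX], sales at record prices and hidden keys as in [HMM], and a stationary version of the coverage function of [FNSZ20]. The keys are hidden by a Ruzsa–Szemerédi construction of the kind used in [GKK].

**Notation and standard facts.** Write $\partial_ef(X)=f(X+e)-f(X-e)$, which is nonincreasing in $X$. Let $X(s)$ contain each element of $X$ independently with probability $s$. For nonnegative submodular $f$ we use two facts.

- **(F1)** If a random set $Z$ contains each element with probability at most $q$, then $\mathbb Ef(X\cup Z)\ge(1-q)f(X)$ [BFNS, Lemma 2.2].
- **(F2)** The function $s\mapsto\mathbb Ef(X(s))$ is concave, with derivative $\sum_{e\in X}\mathbb E\,\partial_ef(X(s))$.

## 2. The algorithm

Fix $\beta>0$, a large integer $b$, and a threshold $\theta>0$. Define
$$D=\frac{1+\beta}{(1+\beta/b)^b-1},\qquad W_i=D(1+\beta/b)^{b-i},\qquad r=1+\beta+2D .$$
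As $b\to\infty$, $r$ tends to $(1+\beta)\coth(\beta/2)$.

Each vertex $v$ has $b$ slots, each with a price that is initially 0. Write the prices in sorted order as $p_v(1)\le\dots\le p_v(b)$, and put
$$\ell_v=p_v(1),\qquad T_v=\frac1b\sum_{i=1}^b W_i\,p_v(i).$$
The stored set $S$ is initially empty.

> When $e=uv$ arrives, compute $w_e=\mathbb E\,\partial_ef(S(1/b))$.
>
> If $w_e\le T_u+T_v+\theta$, discard $e$.
>
> Otherwise add $e$ to $S$ and put $g_e=w_e-\ell_u-\ell_v$. Assign $e$ to a cheapest slot at $u$ and a cheapest slot at $v$, and raise both prices by $g_e$.

Let $t(m)=\frac D\beta\big((1+\beta/b)^m-1\big)$. Then
$$t(b)=1+1/\beta,\qquad t(m+1)-t(m)=\frac{\beta t(m)+D}{b}=\frac{W_{b-m}}b .$$
If $m_v(s)$ counts the prices at $v$ that exceed $s$, then $T_v=\int_0^\infty t(m_v(s))\,ds$. In particular $T_v\ge(1+1/\beta)\ell_v$. Hence $g_e>0$, and $T_v$ never decreases.

**Lemma 4.** $w(S)/b+\sum_vT_v\le r\,g(S)/b$.

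*Proof.* Storing $e=uv$ raises $m_u(s)$ by one for $s\in[\ell_u,\ell_u+g_e)$. Since $m_u(s)=b$ for $s<\ell_u$, the increase of $bT_u$ is
$$\int_{\ell_u}^{\ell_u+g_e}\big(\beta t(m_u(s))+D\big)\,ds\le \beta T_u-(1+\beta)\ell_u+Dg_e .$$
The same holds at $v$. Because $T_u+T_v\le w_e$, the quantity $w(S)+b\sum_xT_x$ rises by at most
$$(1+\beta)(w_e-\ell_u-\ell_v)+2Dg_e=rg_e.\qquad\square$$

**Lemma 5.** Reserve any set of slots, of total final price $L$. We can find $B\subseteq S$ whose edges occupy distinct unreserved slots, with $w(B)\ge g(S)-L$.

*Proof.* Block the reserved slots. Undo the stored edges in reverse order, restoring the old prices. If both slots of an edge are unblocked, add the edge to $B$ and block them. We maintain
$$w(B)+L\ \ge\ g(\text{undone edges})+\text{current total price of the blocked slots}.$$
If $e$ is added, both sides rise by $w_e$, which equals $g_e$ plus the two restored prices. Otherwise the price of a blocked slot falls by $g_e$, so the right side does not rise. At the end all prices are 0. $\square$

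The next lemma is proved in Section 3.

**Lemma 6 (rounding).** For every $\eta>0$ the following holds for all large $b$. Let $B$ be a subgraph of maximum degree at most $b$, and let $c\in[0,1]$. Let $H$ be a matching whose vertices have degree at most $(1-c)b$ in $B$. Put $R=B(1/b)$. In polynomial time we can sample a matching $M\subseteq B\cup H$ with
$$\mathbb Ef(M)\ge(1-\eta)\big[(1-c^2)\,\mathbb Ef(R)+c^2\,\mathbb Ef(R\cup H)\big]-\eta\,\mathrm{OPT}.$$

### Proof of Theorem 1

At the end of the stream, let $A=S(1/b)$. For a matching $H\subseteq S$ put
$$G=f(\emptyset)+g(S)/b,\qquad \Delta(H)=\mathbb Ef(A\cup H)-\mathbb Ef(A),\qquad T(H)=\sum_{v\in V(H)}T_v .$$
Summing marginals in arrival order gives, for every $X\subseteq S$,
$$\mathbb Ef(A\cap X)\ge f(\emptyset)+w(X)/b,\quad\text{with equality for }X=S. \tag{1}$$

**An upper bound on OPT.** Let $O$ be an optimal matching and $O'=O\cap S$. A discarded edge $uv$ has expected marginal at most $T_u+T_v+\theta$ with respect to $A$. By (F1) and submodularity,
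$$(1-1/b)\,\mathrm{OPT}\le\mathbb Ef(A\cup O)\le \mathbb Ef(A)+\Delta(O')+\sum_{v\notin V(O')}T_v+n\theta .$$
By (1) and Lemma 4,
$$(1-1/b)\,\mathrm{OPT}\le rG+\Delta(O')-T(O')+n\theta. \tag{2}$$

**Matchings inside $S$.** Take a matching $H\subseteq S$ and $j\in\{0,\dots,b\}$. Reserve the $j$ cheapest slots at each vertex of $H$. Obtain $B$ from Lemma 5, and let $R=A\cap B$. Submodularity gives
$$f(R\cup H)+f(A)\ge f(A\cup H)+f(A\cap(B\cup H)).$$
Stored edges have positive weights. So by (1),
$$\mathbb Ef(R)\ge f(\emptyset)+w(B)/b,\qquad \mathbb Ef(R\cup H)\ge f(\emptyset)+w(B)/b+\Delta(H).$$
Lemma 6 with $c=j/b$ therefore yields a matching in $S$ of expected value at least $(1-\eta)\mathrm{val}(H,j)-\eta\,\mathrm{OPT}$, where
$$\mathrm{val}(H,j)=G+(j/b)^2\Delta(H)-\frac1b\sum_{v\in V(H)}\sum_{i\le j}p_v(i).$$
Given numbers $r\ge W'_1\ge\dots\ge W'_b\ge0$, choose $j$ at random with $\Pr[j\ge i]=W_i'/r$. Averaging gives
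$$r\max_j\mathrm{val}(H,j)\ge rG+Q\,\Delta(H)-\frac1b\sum_{v\in V(H)}\sum_iW_i'\,p_v(i),\qquad Q=\sum_i\frac{2i-1}{b^2}W_i'. \tag{3}$$

**Part (a).** Use the minimizing $\beta$, and output the best matching in $S$. Take $W'=W$, which is allowed because $W_1\le1+\beta+D\le r$. As $b\to\infty$,
$$Q\to\frac{2(1+\beta)(e^\beta-1-\beta)}{\beta^2(e^\beta-1)}=1.14\ldots>1 .$$
Apply (3) with $H=O'$ if $\Delta(O')\ge0$, and with $H=\emptyset$ otherwise. In both cases
$$r\max_j\mathrm{val}(H,j)\ge rG+\Delta(O')-T(O'). \tag{4}$$
By (2), the ratio tends to $r^*$ as $\eta$, $1/b$ and $n\theta/\mathrm{OPT}$ tend to 0.

**Part (b).** Take $\beta=\ln3$, so that $r\to2+2\ln 3$ and $D/r\to1/4$. Build $H$ greedily: among the edges $e=uv$ of $S$ disjoint from $H$, repeatedly add one of largest positive surplus $\Delta(H+e)-\Delta(H)-T_u-T_v$.

The final surplus of an edge of $O'$ is at most the surplus with which the first edge of $H$ meeting it was chosen. It is at most 0 if there is no such edge. Each edge of $H$ is charged at most twice. Since $\Delta$ is monotone and submodular,
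$$\Delta(O')-T(O')\le\Delta(H)+2\big(\Delta(H)-T(H)\big)=3\Delta(H)-2T(H).$$
Use (3) with $W_i'=\min(2W_i,r)$. The subtracted term is at most $2T(H)$, and
$$Q\to(2+2\ln3)\int_0^1x\min(3^{1-x},2)\,dx=3.04\ldots>3 .$$
So (4) holds again. The algorithm applies Lemma 6 for every $j$ and outputs the best result.

**Choosing $\theta$.** Let $f_{\max}$ be the largest value of $f(\{e\})-f(\emptyset)$ seen so far. If it never becomes positive, the empty matching is optimal.

Run one copy of the algorithm for each power of two $\theta\in[\eta f_{\max}/(2n),f_{\max}]$, and return the best output. A copy with $\theta>f_{\max}$ would have stored nothing, so it can be started when it enters this range. At the end, some copy has $n\theta\le\eta\,\mathrm{OPT}$.

**Space.** An update changes a price from $\ell_u$ to $w_e-\ell_v$. The new price exceeds $(1+1/\beta)\ell_u+\theta$ and is at most $f_{\max}$. So each slot is updated $O_\eta(\log n)$ times. The graph has a vertex cover of size at most $2\nu$, so $|S|=O_\eta(\nu b\log n)$ in each of the $O_\eta(\log n)$ copies. Zero prices are not stored.

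**Computing expectations.** In (a), enumerate the subsets of $S$. In (b), all marginals lie in $[0,f_{\max}]$. Polynomially many samples therefore estimate all expected marginals to within $\theta/n^2$, except with probability $\eta$. Lemmas 4 and 5 hold for arbitrary numbers $w_e$. Every other inequality involves $O(n^2)$ estimates, and so changes by $O(\theta)$. $\square$

## 3. Proof of the rounding lemma

Fix a small $\epsilon>0$. In this section, constants in $O(\cdot)$ depend only on $\epsilon$.

### Step 1: bounding the marginals

Let $Z$ contain each edge independently with probability $z_e$, where $z_e=\epsilon$ on $H$ and $z_e=\epsilon/b$ on $B\setminus H$. Put
$$\tilde f(X)=\mathbb Ef(X\cup Z),\qquad a_e=\mathbb E[\partial_ef(Z)^+].$$
The function $\tilde f$ is nonnegative and submodular, and $\partial_e\tilde f\le a_e$. By (F1), $\tilde f\ge(1-\epsilon)f$.

Any matching $N$ can be converted into a random matching $N'\subseteq N\cup Z$ with
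$$\mathbb Ef(N')\ge(1-4\epsilon)\tilde f(N). \tag{5}$$
To do so, list $Z$ and then $N\setminus Z$, each in a fixed order. Keep an edge if its marginal with respect to its predecessors is positive and no other edge of $Z$ touches it. The kept edges form a matching, whose value is at least $f(\emptyset)$ plus their marginals.

Condition on whether $e\in Z$. The positive part of the marginal of $e$ is nonincreasing in $Z-e$. So is the indicator that $e$ is untouched, and this event has probability at least $1-4\epsilon$. By Harris's inequality the two are nonnegatively correlated, which proves (5).

For $N=\emptyset$, the same argument gives $\mathrm{OPT}\ge(1-4\epsilon)\sum_ez_ea_e$. Together with (5), this yields
$$\frac1b\sum_{e\in B}a_e+\sum_{e\in H}a_e+\tilde f(\emptyset)+\tilde f(H)=O(\mathrm{OPT}). \tag{6}$$

### Step 2: a random matching process

For $t\in[0,1]$ put
$$y=\frac{1-3\epsilon}b,\qquad d_v=y\deg_B(v),\qquad h_v=d_v+2\epsilon,\qquad q_v=q_v(t)=1-th_v\ge\epsilon .$$
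We run a Markov process with a matching $M_t$, initially empty, and a set $U_t$ of free vertices, initially all vertices. Define
$$L_v=\sum_{x\in U_t:\,vx\in B}\frac y{q_x},\qquad \kappa_v=\min\Big(1,\frac{d_v+\epsilon}{L_v}\Big),$$
with $\kappa_v=1$ if $L_v=0$. There are two kinds of transition.

- An edge $uv\in B$ with both ends free *fires* at rate $\rho_{uv}=y\kappa_u\kappa_v/(q_uq_v)\le y/\epsilon^2$. It joins $M_t$, and its ends leave $U_t$. For all other pairs set $\rho_{uv}=0$.
- A free vertex $v$ *retires* from $U_t$ at rate $h_v/q_v-\sum_x\rho_{vx}$. This rate is at least $\epsilon$, because $\kappa_vL_v\le d_v+\epsilon$.

The rates are bounded, so the process can be simulated in polynomial time.

A free vertex leaves at total rate exactly $h_v/q_v$, so $\Pr[v\in U_t]=q_v$. A pair of free vertices loses a member at rate $h_u/q_u+h_v/q_v-\rho_{uv}$. Therefore
$$q_uq_v\le\Pr[u,v\in U_t]\le(1+O(1/b))\,q_uq_v. \tag{7}$$
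It follows that $L_v$ has mean $d_v$ and variance $O(1/b)$. Chebyshev's inequality gives
$$\Pr[\kappa_v<1]=O(1/b). \tag{8}$$

**Claim 7.** Fix distinct vertices $u,v$, and let $M_t^-$ be $M_t$ without its edges at $u$ and $v$. The law of $M_t^-$ and the law of $M_t$ given $u,v\in U_t$ are at $\ell_1$-distance $O(b^{-1/2})$.

*Proof.* Observe only the vertices outside $\{u,v\}$. Record the firings among them, and record each of their other departures as a retirement. Let $\mathcal P$ be the law of this record up to time $t$. The record determines $M_t^-$.

Let $\mathcal Q$ be the law of the process on these vertices that always uses the firing and retirement rates that apply when $u$ and $v$ are free. Given $u,v\in U_t$, the record has density with respect to $\mathcal Q$ proportional to
$$\exp\Big(-\int_0^t(h_u/q_u+h_v/q_v-\rho_{uv})\Big).$$
Only $\rho_{uv}=O(1/b)$ depends on the record. So the conditional law is within $O(1/b)$ of $\mathcal Q$.

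It remains to compare $\mathcal P$ with $\mathcal Q$. Let $\xi_x$ be $y$ times the number of $B$-edges from $x$ to $\{u,v\}$. Since the graph is simple, $\xi_x\le 2y$ and $\sum_x\xi_x^2\le4/b$. The status of $u$ and $v$ changes $L_x$, and hence $\ln\kappa_x$, by $O(\xi_x)$. So the actual rates $\lambda$ of recorded events differ from their rates $\lambda'$ under $\mathcal Q$ as follows.

- For an edge $xx'$, they differ by a factor $1+O(\xi_x+\xi_{x'})$, and $\lambda'=O(y)$.
- For a retirement of $x$, they differ by $O\big(\xi_x+y\sum_{x':\,xx'\in B}\xi_{x'}\big)$, and $\lambda'\ge\epsilon$.

Apply the relative-entropy formula for jump processes, using Jensen's inequality to average over the unobserved status of $u,v$. This gives
$$\mathrm{KL}(\mathcal P\|\mathcal Q)\le\mathbb E\int_0^t\sum\Big(\lambda\ln\frac\lambda{\lambda'}-\lambda+\lambda'\Big)\le\mathbb E\int_0^t\sum\frac{(\lambda-\lambda')^2}{\lambda'} .$$
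By Cauchy–Schwarz and $yb\le1$, the last expression is $O(\sum_x\xi_x^2)=O(1/b)$. Pinsker's inequality completes the proof. $\square$

### Step 3: the process is as good as independent sampling

Let $\varphi(X)=(1-c^2)\tilde f(X)+c^2\tilde f(X\cup H)$. This function is nonnegative and submodular. The function $k_e=a_e-\partial_e\varphi$ is nonnegative and nondecreasing.

Let $P_s=B(1-e^{-sy})$ be independent of the process, and put $\Phi(t)=\mathbb E\varphi(M_t\cup P_{1-t})$. We show that
$$\mathbb E\varphi(M_1)=\Phi(1)\ge\Phi(0)-O(b^{-1/2})\,\mathrm{OPT}. \tag{9}$$

Differentiating,
$$\Phi'(t)=e^{-(1-t)y}\sum_{e\in B}\mathbb E\big[(\rho_e-y\mathbf 1_{e\notin M_t})\,\partial_e\varphi(M_t\cup P_{1-t})\big].$$
For $e=uv$, define two measures on edge sets:
$$\mu_1(X)=\mathbb E[(\rho_e/y)\mathbf 1_{M_t=X}],\qquad \mu_2(X)=\Pr[e\notin M_t,\ M_t^-=X].$$
Use (7), (8), Claim 7 and $\Pr[e\in M_t]=O(1/b)$. They give $\|\mu_1-\mu_2\|_1\le\gamma$, where $\gamma=Cb^{-1/2}$ for a constant $C=C(\epsilon)$.

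Replacing $M_t$ by $M_t^-$ inside $\partial_e\varphi$ can only increase the subtracted term in $\Phi'$. Hence
$$\Phi'(t)\ge-y\sum_{e\in B}(\gamma a_e+E_e),\qquad E_e=\sum_X(\mu_1-\mu_2)^+(X)\ \mathbb E\,k_e(X\cup P_{1-t}).$$
For monotone $f$ we have $k_e\le a_e$, and (9) follows from (6).

For general $f$, note that $(\mu_1-\mu_2)^+$ has mass at most $\gamma$, and is at most $\epsilon^{-2}$ times the law of $M_t$. Also, $M_t\cup P_{1-t}$ is stochastically dominated by $P_K$, where $K=1+\epsilon^{-2}$. With $p(x)=\Pr[k_e(P_K)>x]$, this gives
$$E_e\le\epsilon^{-2}\int_0^\infty\min(\gamma,p(x))\,dx .$$
Let $m=\lceil1/\gamma\rceil$ and $s=mKy$. For large $b$ we have $s\le1/2$. The set $B(s)$ dominates a union of $m$ independent copies of $P_K$, so
$$\Pr[k_e(B(s))>x]\ge1-(1-p(x))^m\ge\frac{\min(\gamma,p(x))}{2\gamma}.$$
Thus $E_e\le2\gamma\epsilon^{-2}\,\mathbb Ek_e(B(s))$.

Let $F(s)=\mathbb E\varphi(B(s))$. By (F2), $0\le F(2s)\le F(s)+sF'(s)$. So
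$$-F'(s)\le F(s)/s\le\varphi(\emptyset)/s+\sum_{e\in B}a_e .$$
Since $y\le s$, (6) gives
$$y\sum_{e\in B}\mathbb Ek_e(B(s))=y\Big(\sum_{e\in B}a_e-F'(s)\Big)=O(\mathrm{OPT}).$$
This proves (9).

### Step 4: adding $H$

Order $H$. Form $N$ from $M_1$ by adding each $e\in H$ whose ends are both free and for which $\partial_e\tilde f(M_1\cup H_{<e})>0$.

Every vertex of $H$ has $q_v(1)\ge(1-2\epsilon)c$. By (7), both ends of $e$ are free with probability at least $(1-4\epsilon)c^2$. The function $X\mapsto\partial_e\tilde f(X\cup H_{<e})^+$ is nonincreasing, with values in $[0,a_e]$. So Claim 7 gives
$$\mathbb E\tilde f(N)\ge\mathbb E\tilde f(M_1)+(1-4\epsilon)c^2\sum_{e\in H}\Big(\mathbb E\,\partial_e\tilde f(M_1\cup H_{<e})^+-\gamma a_e\Big).$$
The positive parts sum to at least $\tilde f(M_1\cup H)-\tilde f(M_1)$. By (6),
$$\mathbb E\tilde f(N)\ge(1-4\epsilon)\,\mathbb E\varphi(M_1)-O(b^{-1/2})\,\mathrm{OPT}.$$

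For large $b$ we have $1-e^{-y}\ge(1-4\epsilon)/b$, so (F2) gives $\Phi(0)\ge(1-4\epsilon)\mathbb E\varphi(R)$. Combine this with (9), (5) and $\tilde f\ge(1-\epsilon)f$. The matching $N'$ satisfies
$$\mathbb Ef(N')\ge(1-13\epsilon)\big[(1-c^2)\mathbb Ef(R)+c^2\mathbb Ef(R\cup H)\big]-O(b^{-1/2})\,\mathrm{OPT}.$$
Take $\epsilon=\eta/13$ and $b$ large. $\square$

## 4. The lower bound

Each vertex carries a random walk, and its price is proportional to the maximum of that walk. Each edge contains a guess of a secret that is revealed only later. Correct guesses let the optimum match every vertex at the moment of its maximum. A wrong guess joins two vertices whose walks afterwards move in opposite directions, so that one of them becomes expensive. The prices then certify that every matching of wrong guesses has small value.

Throughout, $\psi(a)=\big((1-\sqrt a)^+\big)^2$. This function is convex and nonincreasing.

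### 4.1 Walks and prices

A string $\lambda\in\{0,1\}^P$ describes a $\pm1$ walk that starts at 1 and is absorbed at 0. Let $h(\lambda)$ be its maximum, first attained at time $t(\lambda)$. Let $\bar\lambda$ be the complementary string. For an integer $H$, put
$$\Lambda=\{\lambda:h(\lambda)\le H\},\qquad \pi(\lambda)=\min(h(\lambda),12H)/12 .$$
For $\lambda\in\Lambda$, $t=t(\lambda)$ and $z\in\{0,1\}^P$, put
$$a(\lambda,z)=\frac{\pi(\lambda_{\le t}\,z_{>t})+\pi(\lambda_{\le t}\,\bar z_{>t})}{h(\lambda)}>0 .$$

**Lemma 8.** There are $H$ and $P$ such that, for uniform $z$,
$$2\sum_{\lambda\in\{0,1\}^P}\pi(\lambda)+\sum_{\lambda\in\Lambda}h(\lambda)\,\mathbb E_z\psi(a(\lambda,z))\le0.2702\sum_{\lambda\in\Lambda}h(\lambda).$$

*Proof.* Start two infinite walks at $m$, with opposite steps, each absorbed at 0. Let $M_1,M_2$ be their maxima, and let $\Psi_m=\mathbb E\psi\big((M_1+M_2)/(12m)\big)$. The cap in $\pi$ does not affect $\psi(a)$, because reaching the cap forces $a\ge1$.

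A walk from 1 is absorbed almost surely, and reaches $m$ with probability $1/m$. Divide by $2^P$ and let $P\to\infty$. The two terms on the left and the sum on the right tend to
$$\frac16\sum_{m\le12H}\frac1m,\qquad\sum_{m\le H}\frac{\Psi_m}{m+1},\qquad\sum_{m\le H}\frac1{m+1}.$$
Letting $H\to\infty$, it suffices to show that $1/6+\lim_m\Psi_m<0.2702$.

By gambler's ruin, the walk that is absorbed first reaches an integer $x\in[m,2m]$ with probability $2\cdot\frac mx\big(1-\frac x{2m}\big)=\frac{2m}x-1$. When it is absorbed, the other walk is at $2m$. That walk then independently reaches $x\ge2m$ with probability $2m/x$.

So $(M_1+M_2)/m$ converges in law to $Y_1+Y_2$, where $Y_1,Y_2$ are independent with density $2/y^2$ on $[1,2]$ and on $[2,\infty)$ respectively. Thus $\lim\Psi_m=\mathbb E\,I(Y_1)$, where
$$I(x)=\mathbb E\psi\Big(\frac{x+Y_2}{12}\Big)=\int_2^{12-x}\Big(1-\sqrt{\tfrac{x+y}{12}}\Big)^2\,\frac{2\,dy}{y^2}.$$
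This integral is elementary, since $\sqrt{x+y}/y^2$ has antiderivative $-\sqrt{x+y}/y-x^{-1/2}\operatorname{arsinh}\sqrt{x/y}$. One finds $I(1)=0.1168\ldots$ and $I(2)=0.0811\ldots$.

Since $I$ is convex and $\mathbb EY_1=2\ln2$,
$$\tfrac16+\mathbb EI(Y_1)\le\tfrac16+0.117\,(2-2\ln2)+0.082\,(2\ln2-1)<0.2702.\qquad\square$$

Fix these $H$ and $P$. Fix $\eta>0$ with $(0.2702+3\eta)/(1-3\eta)<1/3.7$.

### 4.2 A coverage gadget

**Lemma 9.** There is an integer $R$ such that, for every $J$ and all secrets $j_1,\dots,j_R\in[J]$, there is a weighted coverage function $\Gamma$ on $[R]\times[J]$ with the following properties.

1. $\Gamma\le R$, and each singleton has value at most 1.
2. The restriction of $\Gamma$ to $[i]\times[J]$ depends only on $j_1,\dots,j_{i-1}$.
3. $\Gamma(\{(i,j_i):i\in[R]\})\ge(1-\eta)R$.
4. If $Y$ contains no pair $(i,j_i)$, then $\Gamma(Y)\le a|Y|+R(\psi(a)+\eta)$ for each of the finitely many values $a=a(\lambda,z)$.

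*Proof.* Take independent events $A_{ij}$ of small probability $\delta$ in a finite probability space. An item is a pair $(s,\omega)$ with $s\in[R]$, and its weight is $\Pr[\omega]$. The pair $(i,j)$ covers this item if
$$i\ge s,\qquad \omega\in A_{ij},\qquad\text{and}\qquad \omega\notin A_{i'j_{i'}}\text{ for all }s\le i'<i .$$
Property 2 is immediate. The total weight is $R$, and a singleton has value $\sum_{s\le i}\delta(1-\delta)^{i-s}\le1$. The set in property 3 has value at least $R-1/\delta$, so we take $R\ge1/(\eta\delta)$.

For $a\ge1$, property 4 follows from property 1. Suppose $a<1$. An item born at $s$ can be covered only in steps $s,\dots,s+L-1$, where $L$ is geometric with parameter $\delta$ (add fictitious steps after $R$). The variable $L$ is independent of the events indexed by $Y$. If $Y$ has $m$ elements in these steps, the item is covered with probability $1-e^{-\delta'm}$, where $\delta'=-\ln(1-\delta)$.

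Use the tangent bound $1-e^{-x}\le(1-y+y\ln y)+yx$ with $y=e^{-\sigma\delta L}$ and $\sigma>0$. For a given value of $L$, each element of $Y$ is counted for at most $L$ values of $s$. Hence
$$\Gamma(Y)\le R\,\mathbb E[1-y+y\ln y]+|Y|\,\mathbb E[\delta'Ly].$$
As $\delta\to0$, $\delta L$ tends in law to an exponential variable of mean 1. So the two expectations tend to $\big(1-\frac1{1+\sigma}\big)^2$ and $\frac1{(1+\sigma)^2}$. Choose $\sigma$ with $(1+\sigma)^{-2}$ slightly below $a$. Then choose $\delta$ small enough for all the values $a$. $\square$

### 4.3 Hidden labels

The stream has rounds $\tau=(t,i)\in\{0,\dots,P\}\times[R]$, in lexicographic order. Let $\tau_0=(0,1)$. Each round has an independent uniform secret $j_\tau\in[J]$.

Fix a large constant $q$, and let $W\to\infty$. For $J=\lfloor e^{W/(6q)}\rfloor$, there are vectors $u_1,\dots,u_J\in\{0,1\}^{qW}$ with $W$ ones each and pairwise inner products at most $2W/q$. To see this, choose one position at random in each of $W$ blocks of size $q$, and apply Chernoff's bound.

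For $v\in\mathbb Z_{2W}^{qW}$, let $\chi_j(v)=1$ if $\langle v,u_j\rangle\bmod 2W$ is at least $W$, and $\chi_j(v)=0$ otherwise. Adding $u_j$ to $v$ flips $\chi_j$.

Let $X$ be the following product group. It has one coordinate $x_{\tau,s}\in\mathbb Z_{2W}^{qW}$ for each round $\tau=(t,i)$ and each $s$ with $t<s\le P$. It also has one extra coordinate in $\mathbb Z_{2^PJ}$. The *label* $z(x)\in\{0,1\}^P$ is given by
$$z_s(x)=\bigoplus_{\tau=(t,i):\ t<s}\chi_{j_\tau}(x_{\tau,s}).$$
All labels are equally frequent. In round $(t,i)$, the prefix $z(x)_{\le t}$ is determined by earlier secrets.

Call $x$ *regular* if $\langle x_{\tau,s},u_{j_\tau}\rangle\bmod W<W-2W/q$ for all $(\tau,s)$. For large $q$ and $W$, at most an $\eta$ fraction of the points are irregular.

For a round $\tau=(t,i)$, a guess $j\in[J]$ and $d\in\{0,1\}^P$, define a shift $\sigma_{\tau,j}(d)\in X$. For each $s$ with $d_s=1$, it has

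- $u_j$ in coordinate $(\tau,s)$, if $s>t$;
- $u_{j_{\tau_0}}$ in coordinate $(\tau_0,s)$, if $s\le t$.

Its other coordinates are zero. The shift depends only on earlier secrets, and
$$z(x+\sigma_{\tau,j}(d))=\begin{cases}z(x)\oplus d&\text{if }j=j_\tau,\\ z(x)\oplus(d_{\le t}0\cdots0)&\text{if }j\ne j_\tau\text{ and }x\text{ is regular.}\end{cases} \tag{10}$$

### 4.4 The instance

Each side of the bipartite graph is a copy of $[R]\times\{0,1\}^P\times X$. Thus $n=\Theta(|X|)$ and $\log n=\Theta(W\log W)$, so $J=n^{\Omega(1/\log\log n)}$.

Give each pair $(\lambda,j)$ a distinct offset $o_{\lambda,j}$ in the extra coordinate. Consider tuples
$$(\lambda,x,i,j,k)\in\Lambda\times X\times[R]\times[J]\times\{0,1\}^P .$$
Such a tuple belongs to round $\tau=(t,i)$, where $t=t(\lambda)$. If $k_{\le t}=z(x)_{\le t}$, it defines a *potential edge* with left and right ends
$$\big(i,\,k,\,x+\sigma_{\tau,j}(\lambda\oplus k)\big)\quad\text{and}\quad\big(i,\,k,\,x+\sigma_{\tau,j}(\bar\lambda\oplus k)+o_{\lambda,j}\big).$$
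The edge is *correct* if $j=j_\tau$, and *wrong* otherwise. Its ends determine $i$, $k$, $(\lambda,j)$ and then $x$, so the graph is simple.

The edges with a given $(\lambda,x)$ form a *pool*. Each pool has its own copy of $\Gamma$, with secrets $j_{(t,1)},\dots,j_{(t,R)}$ and weights multiplied by $h(\lambda)$. In that copy, the edge covers what $(i,j)$ covers. The objective $f$ is the sum over all pools.

Toss an independent coin for every tuple, deleting it with probability $\eta$. The surviving potential edges arrive round by round. The function $f$ does not depend on the coins. By Lemma 9(2), neither the stream nor the oracle depends on $j_\tau$ until round $\tau$ is over.

### 4.5 Proof of Theorem 2

Put $U=R|X|\sum_{\lambda\in\Lambda}h(\lambda)$.

**The optimum is large.** For every $(\lambda,x,i)$, take the correct edge with $k=z(x)$. By (10), its ends have labels $\lambda$ and $\bar\lambda$. Either end determines $\lambda$ and then $x$, so these edges form a matching.

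By Lemma 9(3), this matching has value at least $(1-\eta)U$. Deleting one of its edges costs at most $h(\lambda)$. These costs have total expectation $\eta U$, so Chebyshev's inequality gives $\mathrm{OPT}\ge(1-3\eta)U$ with probability $1-o(1)$.

**Wrong edges are worth little.** Give a left vertex with label $z$ the price $\pi(z)$, and a right vertex with label $z$ the price $\pi(\bar z)$. The prices sum to $2R|X|\sum_\lambda\pi(\lambda)$.

Suppose $x$ is regular. By (10), the two prices on any wrong edge of the pool $(\lambda,x)$ sum to $h(\lambda)\,a(\lambda,z(x))$. By Lemma 9(4), a set of wrong edges in this pool is worth at most the prices of its ends plus
$$R\,h(\lambda)\big(\psi(a(\lambda,z(x)))+\eta\big).$$
The pools with irregular $x$ are worth at most $\eta U$ in total. A matching pays each price at most once. By Lemma 8, every matching of wrong edges has value at most $(0.2702+2\eta)U$.

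**Few correct edges are output.** Consider a deterministic algorithm with $m$ bits of memory. Reveal each secret to it for free once that round has ended.

Fix a round $\tau$, all other secrets, and the coins of all other rounds. The coins of round $\tau$ form independent blocks $Z_1,\dots,Z_J$, one for each guess. The memory state $\Pi$ at the end of the round is a function of these blocks, and does not depend on $j_\tau$. Measuring mutual information in nats, $\sum_j\mathrm I(\Pi;Z_j)\le m$.

Given $j_\tau=j$, the set $Y$ of correct round-$\tau$ edges in the output is a function of $\Pi$. Let $g=\eta|Y|$ if all edges of $Y$ survived, and $g=0$ otherwise. If $\Pi$ and $Z_j$ were independent, we would have
$$\mathbb Ee^{g}\le1+\mathbb E\big[e^{\eta|Y|}(1-\eta)^{|Y|}\big]\le2 .$$
The Donsker–Varadhan inequality, $\mathbb E_{\mathcal P}\,g\le\mathrm{KL}(\mathcal P\|\mathcal Q)+\ln\mathbb E_{\mathcal Q}e^g$, now gives $\mathbb Eg\le \mathrm I(\Pi;Z_j)+\ln2$.

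Average over $j$ and sum over the constantly many rounds. Counting invalid outputs as empty, the expected number of correct edges in the output is $O(m/J+1)$. This is $o(|X|)$ when $m\le n^{1+c/\log\log n}$ and $c$ is small.

Each edge is worth at most $H$. So with probability $1-o(1)$, the output is either invalid or has value at most $(0.2702+3\eta)U$. By the choice of $\eta$, this is below $\mathrm{OPT}/3.7$ by a constant factor. For a randomized algorithm, averaging over its random bits gives a fixed input on which the same holds with probability $1-o(1)$. $\square$

## 5. Matchoids: proof of Theorem 3

We use the streaming rule of [GJS], with the slack factor of [LW]. The new part is Lemma 10. Discard loops. We may assume that each element $e$ lies in $p_e\in[1,p]$ of the sets $N_i$. Sums over $i$ that involve $e$ range over these sets.

A stored element has a weight $w_i(e)$ in each of its matroids. Let $S_i^s=\{e\in S\cap N_i:w_i(e)>s\}$. For a feasible set $I$, write $I_i=I\cap N_i$ and define
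$$V_i(I)=\int_0^\infty\big(\mathrm{rk}_i(S_i^s\cup I_i)-|I_i|\big)\,ds,\qquad \tau_i(e\mid I)=\big|\{s\ge0:e\in\mathrm{span}_i(S_i^s\cup I_i)\}\big| .$$
The last expression is the length of an interval starting at 0, and is infinite if $I_i$ spans $e$. It is nondecreasing in both $I$ and $S$. Write $\tau_i(e)=\tau_i(e\mid\emptyset)$. Two identities follow from the definitions.

- (i) Adding $e$ to $S$ raises $V_i(I)$ by $(w_i(e)-\tau_i(e\mid I))^+$.
- (ii) If $I_i$ does not span $e$, then $V_i(I)-V_i(I+e)=\tau_i(e\mid I)$.

Fix $C>1$ and $\theta>0$.

> When $e$ arrives, let $w_e=\partial_ef(S)$. If $w_e>C\sum_i\tau_i(e)+\theta$, store $e$ with $g_e=w_e-\sum_i\tau_i(e)$ and $w_i(e)=\tau_i(e)+g_e$.

By (i), storing $e$ raises each of its $V_i(\emptyset)$ by exactly $g_e$, and each $V_i(I)$ by at most $g_e$.

**Lemma 10.** In polynomial time we can find a feasible $I\subseteq S$ with $w(I)\ge g(S)$.

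*Proof.* Start with $I=\emptyset$, and remove the elements of $S$ in reverse order. After removing $e$, add it to $I$ exactly when $\tau_i(e\mid I)<w_i(e)$ in all of its matroids. This keeps $I$ feasible. For the current $S$ and $I$, consider the potential
$$w(I)+\sum_iV_i(I)-\sum_{e\in S}(p_e-1)g_e .$$
It starts at $g(S)$ and ends at $w(I)$, so it suffices to show that it never decreases.

If $e$ is not added, then by (i) one of its $V_i(I)$ is unchanged. Each of the other $p_e-1$ falls by at most $g_e$, and the last term compensates.

If $e$ is added, then by (i) and (ii) each of its $V_i$ falls by exactly $w_i(e)$. These losses sum to $w_e+(p_e-1)g_e$, so the potential is unchanged. $\square$

Output this $I$. By submodularity, $f(I)\ge f(\emptyset)+g(S)$.

**Ratio.** Let $O$ be optimal. At most $\mathrm{rk}_i(S_i^s)$ elements of $O$ lie in the span of $S_i^s$. So at the end of the stream,
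$$\sum_{e\in O}\sum_i\tau_i(e)\le\sum_iV_i(\emptyset)\le p\,g(S).$$
Every element then satisfies $w_e\le C\sum_i\tau_i(e)+\theta$. For a stored element this holds because $\tau_i(e)\ge w_i(e)$.

For linear $f$, we get $f(O)\le pC\,g(S)+n\theta$. Take $C$ close to 1.

For monotone $f$, stored elements satisfy $g_e\ge(1-1/C)w_e$. Therefore
$$f(O)\le f(S)+\sum_{e\in O\setminus S}w_e\le f(\emptyset)+\Big(\frac C{C-1}+pC\Big)g(S)+n\theta .$$
Taking $C=1+1/\sqrt p$ gives the factor $(\sqrt p+1)^2$. In both cases, choose $\theta$ by parallel copies as in Section 2.

**Space.** When $e$ is stored, $C\tau_i(e)+\theta<w_i(e)\le f_{\max}$. So $e$ raises the rank of $S_i^s$ at some level $s=\theta C^j\le f_{\max}$ with $j\ge0$. Hence $S\cap N_i$ is a union of $O_{p,\varepsilon}(\log n)$ independent sets.

A maximal feasible subset $I'$ of $S$ spans each stored element in one of its matroids. Since $\sum_i|I'\cap N_i|\le pk$, each copy stores $O_{p,\varepsilon}(k\log n)$ elements. There are $O_{p,\varepsilon}(\log n)$ copies. $\square$
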